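# Optimal control to an exact target under homogenization: stability in the plane, instability in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether optimal control problems for the heat equation with the terminal constraint $y(T)=0$ are stable under periodic homogenization. For smooth conductivities the answer depends on the dimension. In the plane, and for isotropic media in every dimension, null controllability is uniform in the period, and optimal values, optimal controls and minimal times converge. In every dimension $d\ge3$ there is a smooth periodic medium and a fixed smooth initial state for which the optimal cost is at least $\exp(e^{c/\varepsilon})$ and the minimal time is at least $e^{c/\varepsilon}$. The counterexample comes from a smooth periodic elliptic operator with a Dirichlet eigenfunction on a half-cylinder that decays doubly exponentially.

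## 1. Introduction

Papageorgiou, Rădulescu and Repovš [13] proved that the value and the optimal pairs of a parabolic control problem are stable when the operators in the state equation G-converge. The model case is homogenization. In their theorem the final state is free. We study what happens when it is prescribed, as in the minimal-norm and minimal-time problems.

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$. "Periodic" means $2\pi\mathbb Z^d$-periodic. Let $A$ be a smooth periodic field of real symmetric positive definite matrices. Let $\rho$ be periodic, measurable and bounded between two positive constants. Put $A_\varepsilon=A(\cdot/\varepsilon)$ and $\rho_\varepsilon=\rho(\cdot/\varepsilon)$. Let $A_0$ be the homogenized matrix and $\rho_0$ the mean of $\rho$. For $\varepsilon\ge0$ and a nonempty open set $\omega\subset\Omega$, consider
$$
\rho_\varepsilon\partial_ty-\operatorname{div}(A_\varepsilon\nabla y)=1_\omega v\ \text{ in }\Omega,\qquad y|_{\partial\Omega}=0,\qquad y(0)=\xi\in L^2(\Omega).\tag{1.1}
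$$
A *smooth domain* is a bounded connected open set with nonempty $C^\infty$ boundary, in $\mathbb R^d$ or in $\mathbb T^d$. On the torus we take $\varepsilon=0$ or $1/\varepsilon\in\mathbb N$.

Fix $T,R>0$ and a continuous functional $\Theta:C([0,T];L^2(\Omega))\to[0,\infty)$, not necessarily convex. Define
$$
m_\varepsilon(\xi)=\inf\Big\{\Theta(y)+\int_0^T\|v(t)\|_{L^2(\omega)}^2\,dt:\ y(T)=0\Big\},
$$
$$
T_\varepsilon(\xi)=\inf\big\{t>0:\ y(t)=0\text{ for some }v\text{ with }\|v\|_{L^\infty(0,t;L^2(\omega))}\le R\big\}.
$$

### Previous results

When the target is a ball of positive radius, stability is known in all dimensions (Zuazua [16]; Tucsnak, Wang and Wu [15]). For the exact target one needs null controllability with a cost independent of $\varepsilon$.

- **Dimension one.** López and Zuazua [11] proved uniform null controllability for $C^2$ periodic densities. Alessandrini and Escauriaza [1] treated measurable coefficients. Bárcena-Petisco and Tucsnak [3] recently proved convergence of norm-optimal and time-optimal controls under pointwise constraints.
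- **Higher dimensions.** Tebou [14] treated an oscillating density, provided an extra interior control, vanishing in the limit, is added to the equation.

To my knowledge, uniform null controllability of (1.1) itself was open for every $d\ge2$, even for $A=I$ and smooth $\rho$, and no smooth counterexample was known. Some regularity is necessary when $d\ge3$: Filonov [6] constructed Hölder coefficients with a compactly supported eigenfunction, which destroys controllability already for fixed $\varepsilon$.

### Results

**Theorem A (stability).** *Let $\Omega$ be a smooth domain. Assume that $d\le2$, or that $A=aA_*$ with $a$ scalar and $A_*$ a constant matrix.*

1. *There are $\varepsilon_0,C>0$ such that, for $0\le\varepsilon\le\varepsilon_0$, $T>0$ and $\xi\in L^2(\Omega)$, some control satisfies*
$$y(T)=0,\qquad \|v\|_{L^\infty(0,T;L^2(\omega))}\le e^{C(1+T^{-11})}\|\xi\|_{L^2(\Omega)}.$$
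2. *If $\varepsilon\to0$ and $\xi_\varepsilon\to\xi$ in $L^2(\Omega)$, then $m_\varepsilon(\xi_\varepsilon)\to m_0(\xi)$ and $T_\varepsilon(\xi_\varepsilon)\to T_0(\xi)$. Optimal controls for $m_\varepsilon(\xi_\varepsilon)$ exist. Every sequence of them has a subsequence converging strongly in $L^2$ to an optimal control for $m_0(\xi)$.*

**Theorem B (instability).** *Let $d\ge3$ and $\rho=1$. Let $\Omega$ be the cube $(0,\pi)^d$ or the smooth domain $\mathbb T^{d-1}\times(0,\pi)$. There are a smooth periodic $A$ and a function $\xi\in C^\infty(\overline\Omega)$, vanishing on $\partial\Omega$, with the following property. For every nonempty open $\omega\Subset\Omega$ and all $T,R,\Theta$, the numbers $m_0(\xi)$ and $T_0(\xi)$ are finite, but for some $c>0$*
$$
m_\varepsilon(\xi)\ge\exp(e^{c/\varepsilon}),\qquad T_\varepsilon(\xi)\ge e^{c/\varepsilon}
$$
*whenever $1/\varepsilon$ is a sufficiently large integer.*

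Thus, on smooth domains in the above sense, stability holds for all smooth periodic media if and only if $d\le2$. In particular, the stability theorem of [13] does not extend to exact targets, even for linear equations with smooth periodic coefficients.

Theorem B follows from a statement of independent interest.

**Theorem C.** *For $d\ge3$ there are a smooth periodic $A$, a number $\Lambda>0$ and a nonzero smooth real function $\Upsilon$ on $\mathbb T^{d-1}\times[0,\infty)$ such that*
$$
-\operatorname{div}(A\nabla\Upsilon)=\Lambda\Upsilon,\qquad \Upsilon|_{x_d=0}=0,\qquad |\partial^\alpha\Upsilon(x)|\le C_\alpha\exp(-e^{cx_d})\quad\text{for all }\alpha.
$$
*The operator commutes with each reflection $x_i\mapsto-x_i$, $i<d$, and $\Upsilon$ is odd under each of them.*

Krymskii, Logunov and Pagano [9], building on ideas of Pliś and K. Miller, obtained doubly exponential decay with coefficients that are not periodic in $x_d$. We borrow their mechanism of passing from one Fourier mode to a higher one by changing the anisotropy. The new difficulty is periodicity: a perturbation introduced for one mode acts on all the others. For the equation $\Delta u=Vu$, by contrast, Elton [5] excluded superexponential decay under certain periodicity assumptions.

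We do not settle the case of a general anisotropic $A$ on a smooth bounded subset of $\mathbb R^d$ with $d\ge3$, nor that of merely measurable $A$ in the plane.

Sections 2 and 3 prove Theorem A. Sections 4 and 5 are independent of them and prove Theorems C and B.

## 2. An estimate for sums of eigenfunctions

Assume the hypotheses of Theorem A. Constants are independent of $\varepsilon$ and $\lambda$. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and $\|\cdot\|_S$ for the $L^2(S)$ norm.

Let $D=\operatorname{div}(A_\varepsilon\nabla\,\cdot)$ and $L=-\rho_\varepsilon^{-1}D$, with Dirichlet conditions. The operator $L$ is self-adjoint in $L^2(\rho_\varepsilon dx)$, whose norm is uniformly equivalent to $\|\cdot\|$. Let $E_\lambda$ be the span of the eigenfunctions with eigenvalue at most $\lambda$, and put
$$[u]_\lambda=\sup_{k\ge0}\|(L/2\lambda)^ku\|_\omega,\qquad\gamma=11/12.$$

**Proposition 2.1.** *For $0<\varepsilon\le\varepsilon_0$, $\lambda\ge1$ and $u\in E_\lambda$, we have $\|u\|\le e^{C\lambda^\gamma}[u]_\lambda$.*

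Since $[u]_\lambda$ is nonincreasing in $\lambda$, it suffices to treat large $\lambda$.

### 2.1. Standard tools

Fix nonempty open sets $\omega_0\Subset\omega_1\Subset\omega$. We use two smooth cutoffs with values in $[0,1]$:

- $\theta_*$ vanishes near $\overline{\omega_0}$ and equals $1$ outside $\omega_1$;
- $\vartheta$ vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$.

By [7, Lemma 1.1], whose Morse function proof also applies on the torus, there is a smooth $\psi$ such that $0<\psi\le1$ in $\Omega$, $\psi=0$ on $\partial\Omega$, and $\nabla\psi\ne0$ on $\overline\Omega\setminus\omega_0$. Level sets of $\psi$ are taken inside $\Omega$. Hardy's inequality $\|U/\psi\|\le C\|\nabla U\|$ gives, for scalar or $\ell^2$-valued $U\in H_0^1$,
$$
\|\nabla U\|\le C\sqrt\lambda\,\|U\|\quad\Longrightarrow\quad\|U\|\le2\|U\|_{\{\psi\ge c_0\lambda^{-1/2}\}}.\tag{2.1}
$$

We also use the classical interior Carleman estimate [8, Chapter VIII]. Let $O$ be open in a Euclidean space or a flat torus. Let $B$ be real, symmetric and uniformly elliptic. Suppose that $B$ and a real function $g$ are bounded in $C^4(O)$, and that $|\nabla g|\ge c>0$. Then there are $\kappa,\tau_0,C$, depending only on these bounds and the dimension, such that with $\phi=e^{\kappa g}$,
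$$
\tau^{3/2}\|e^{\tau\phi}w\|_{L^2}\le C\|e^{\tau\phi}\operatorname{div}(B\nabla w)\|_{L^2}\qquad(w\in H^2_{\rm comp}(O),\ \tau\ge\tau_0).\tag{2.2}
$$
Summing squares extends (2.2) to $\ell^2$-valued functions.

### 2.2. Low frequencies

Add a variable $s$ and write $X=(s,x)$. Put
$$B=\operatorname{diag}(\rho,A),\qquad B_\varepsilon=\operatorname{diag}(\rho_\varepsilon,A_\varepsilon),\qquad P_\varepsilon=\operatorname{div}_X(B_\varepsilon\nabla_X\,\cdot).$$
Let $Z=[-3,3]\times(\overline\Omega\setminus\omega_0)$. Choose $\phi=e^{\kappa(\psi(x)-s^2)}$ so that (2.2) holds for $P_0$ near $Z$. Write $\|u\|_\tau=\|e^{\tau\phi}u\|_{L^2}$.

**Lemma 2.2.** *There are $\tau_0,c_1,C>0$ with the following property. Suppose that $u\in H^1$ and $f,g\in L^2$ are supported in $Z$, that $P_\varepsilon u=f+\operatorname{div}g$, and that $\tau_0\le\tau\le c_1\varepsilon^{-4/5}$. Then*
$$\|u\|_\tau\le C(\|f\|_\tau+\|g\|_\tau).$$

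*Proof.* We use the classical correctors up to order three; see [4], and [2] for their use in unique continuation. For $\eta=(\eta_0,\eta')\in\mathbb R^{1+d}$, define on periodic functions
$$
\mathcal A_0\chi=\operatorname{div}(A\nabla\chi),\qquad \mathcal A_1\chi=\operatorname{div}(\chi A\eta')+A\eta'\cdot\nabla\chi,\qquad \mathcal A_2\chi=(B\eta\cdot\eta)\chi.
$$
The operators $\mathcal A_0,\mathcal A_2$ are symmetric and $\mathcal A_1$ is skew. Put $\chi_0=1$, and let $\chi_1,\chi_2,\chi_3$ be the mean-zero solutions of
$$
\mathcal A_0\chi_1+\mathcal A_1\chi_0=0,\qquad
\mathcal A_0\chi_2+\mathcal A_1\chi_1+\mathcal A_2\chi_0=B_0\eta\cdot\eta,\qquad
\mathcal A_0\chi_3+\mathcal A_1\chi_2+\mathcal A_2\chi_1=0.
$$
The second equation is solvable by the definition of $B_0$. The third is solvable because, with $\langle\cdot\rangle$ the mean,
$$
\langle\mathcal A_1\chi_2\rangle=-\langle\chi_2\,\mathcal A_1\chi_0\rangle=\langle\chi_1\,\mathcal A_0\chi_2\rangle=-\langle\mathcal A_2\chi_1\rangle.
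$$
Each $\chi_j$ is a homogeneous polynomial of degree $j$ in $\eta$. Its coefficients lie in $W^{2,q}$ for all $q<\infty$, hence in $C^1$.

For smooth $\zeta$, put $\tilde\zeta=\sum_{j=0}^3\varepsilon^j\chi_j(x/\varepsilon,\nabla_X)\zeta$. Then
$$
P_\varepsilon\tilde\zeta=P_0\zeta+\varepsilon^2r_4(x/\varepsilon,\nabla_X)\zeta+\varepsilon^3r_5(x/\varepsilon,\nabla_X)\zeta,\tag{2.3}
$$
where $r_4=\mathcal A_1\chi_3+\mathcal A_2\chi_2$ and $r_5=\mathcal A_2\chi_3$ have bounded coefficients and degrees $4$ and $5$.

Let $u_h=k_h*u$ be a standard mollification at scale $h=\delta/\tau$, where $\delta\le1$. The weight $e^{\tau\phi}$ varies by a bounded factor on balls of radius $h$. Testing the equation with $e^{2\tau\phi}u$ gives $\|\nabla u\|_\tau\le C(\tau\|u\|_\tau+\|f\|_\tau+\|g\|_\tau)$. Hence
$$\|u-u_h\|_\tau\le Ch\|\nabla u\|_\tau\le C\delta(\|u\|_\tau+\|f\|_\tau+\|g\|_\tau).$$
Fix $\delta$ so that $C\delta\le1/4$. If $c_1\le\delta$, then $\varepsilon\le h$.

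Now test the equation with $\tilde\zeta$, where $\zeta=k_h(X_0-\cdot)$. By (2.3),
$$
|P_0u_h(X_0)|\le Ch^{-d-1}\int_{|X-X_0|<h}\big(|f|+h^{-1}|g|+\varepsilon^2h^{-4}|u|\big)\,dX.
$$
Therefore (2.2) yields
$$\|u_h\|_\tau\le C\big(\|f\|_\tau+\|g\|_\tau+\varepsilon^2\tau^{5/2}\|u\|_\tau\big).$$
Since $\varepsilon^2\tau^{5/2}\le c_1^{5/2}$, the lemma follows for small $c_1$. ∎

*Proof of Proposition 2.1 when $\lambda^{11/20}\le c_1\varepsilon^{-4/5}$.* Take $\tau=\lambda^{11/20}$. Following Lebeau and Robbiano [10], we pass to an elliptic equation: $F(s)=\cosh(s\sqrt L)u$ satisfies $P_\varepsilon F=0$ in $\mathbb R\times\Omega$. Moreover,
$$
c\|u\|\le\|F(s)\|\le Ce^{|s|\sqrt\lambda}\|u\|,\qquad\|\nabla_XF(s)\|\le C\sqrt\lambda\,\|F(s)\|.
$$
Let $Q=(-3,3)\times\Omega$ and $\mathcal N=\|e^{\tau\phi}F\|_{L^2(Q)}$. Restricting to $|s|\le1$ gives $\mathcal N\ge c\exp(\tau e^{-\kappa})\|u\|$.

Put $\theta=\vartheta(3-|s|)\,\theta_*(x)\,\vartheta(\tau\psi(x))$. Apply Lemma 2.2 to $\theta F$, with $f=B_\varepsilon\nabla\theta\cdot\nabla F$ and $g=FB_\varepsilon\nabla\theta$. This gives
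$$
\mathcal N\le C\tau\,\big\|e^{\tau\phi}(|F|+|\nabla_XF|)\big\|_{L^2(Q\cap\{\theta\ne1\})}.
$$
The set $\{\theta\ne1\}$ is covered by three regions, whose contributions we estimate in turn.

- On $\{\psi\le1/\tau\}$ we have $\tau\phi\le\tau e^{-\kappa s^2}+C$. On $\{\psi\ge c_0\lambda^{-1/2}\}$ we have $\tau\phi\ge\tau e^{-\kappa s^2}+c\lambda^{1/20}$. By (2.1), applied for each $s$, the first region contributes at most $C\tau\sqrt\lambda\,e^{-c\lambda^{1/20}}\mathcal N$.
- The region $\{|s|\ge2\}$ contributes at most $C\tau\sqrt\lambda\exp(\tau e^{-3\kappa}+3\sqrt\lambda)\|u\|$.
- By Caccioppoli's inequality, $\{x\in\omega_1\}$ contributes at most $e^{C\tau}\|F\|_{L^2((-4,4)\times\omega)}$.

For large $\lambda$, the first two contributions are each at most $\mathcal N/4$. The power series of $\cosh$ gives $\|F(s)\|_\omega\le e^{|s|\sqrt{2\lambda}}[u]_\lambda$. Thus $\|u\|\le e^{C\tau}[u]_\lambda$. ∎

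### 2.3. High frequencies

Put $\mu=\lambda+\varepsilon^{-2}$. We prove that, for small $\varepsilon$,
$$\|u\|\le e^{C\mu^{2/3}}[u]_\lambda\qquad(u\in E_\lambda).\tag{2.4}$$
If $\lambda^{11/20}>c_1\varepsilon^{-4/5}$, then $\mu^{2/3}\le C\lambda^{11/12}$. So (2.4) completes the proof of Proposition 2.1.

The structural hypothesis of Theorem A is used only here. It provides a smooth diffeomorphism $\Phi$, with $\Phi-\mathrm{id}$ periodic, such that
$$\Big(\frac{\Phi'A\,\Phi'^{\,T}}{\det\Phi'}\Big)\circ\Phi^{-1}=aA_*,$$
where $a>0$ is smooth and periodic and $A_*$ is constant. If $A=aA_*$, which includes $d=1$, take $\Phi=\mathrm{id}$. If $d=2$, the metric $A^{-1}$ on $\mathbb T^2$ is conformal to a flat metric by uniformization. Take its developing map, composed with the linear map that restores the period lattice.

Let $\Phi_\varepsilon=\varepsilon\Phi(\cdot/\varepsilon)=\mathrm{id}+O(\varepsilon)$. Change variables by $\Phi_\varepsilon$ and multiply the unknown by $\sqrt{a(\cdot/\varepsilon)}$. Up to bounded positive factors, this turns $D$ into $\operatorname{div}(A_*\nabla\,\cdot)$ plus a potential of size $O(\varepsilon^{-2})$. A reduction of this kind is used in dimension one in [11].

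Apply (2.2) with $g=\psi$ and undo the transformation. For $w$ compactly supported in $\Omega\setminus\overline{\omega_0}$ we get
$$
\tau^{3/2}\|W_1w\|\le C\|W_1Dw\|+C\varepsilon^{-2}\|W_1w\|,\qquad W_1=\exp\big(\tau(e^{\kappa\psi\circ\Phi_\varepsilon}-1)\big).\tag{2.5}
$$

A sum of eigenfunctions need not satisfy a pointwise differential inequality. However, the $\ell^2$-valued function
$$U=\big((L/4\mu)^ku\big)_{k\ge0}$$
does, because $DU_k=-4\mu\rho_\varepsilon U_{k+1}$. We have
$$
|DU|\le C\mu|U|,\qquad\|\nabla U\|\le C\sqrt\mu\,\|U\|,\qquad\|u\|\le\|U\|,\qquad\|U\|_\omega\le2[u]_\lambda.
$$
For smooth $\zeta$, Caccioppoli's inequality gives $\|\zeta\nabla U\|\le C\|(\sqrt\mu\,|\zeta|+|\nabla\zeta|)U\|$. Each cutoff $\theta$ below satisfies $|[D,\theta]U|\le\mu^C(|U|+|\nabla U|)$. Put
$$\sigma=\varepsilon\mu^{2/3}\ge\mu^{1/6}.$$

**Step 1: the interior.** Take $\tau=C_1\mu^{2/3}$ with $C_1$ large, so that $\tau\varepsilon=C_1\sigma$. Apply (2.5) to $\theta U$, where $\theta=\theta_*\vartheta(\psi/\varepsilon)$. The terms of size $\mu$ are absorbed, leaving
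$$\|W_1\theta U\|\le C\|W_1[D,\theta]U\|.$$
There are constants $C_0$ and $K\ge1$, independent of $C_1$, such that $W_1\le e^{C_0\tau\varepsilon}$ on $\{\psi\le\varepsilon\}$ and $W_1\ge e^{(C_0+1)\tau\varepsilon}$ on $\Omega'=\{\psi\ge K\varepsilon\}$. The commutator is supported in $\{\psi\le\varepsilon\}\cup\overline{\omega_1}$. Hence
$$\|U\|_{\Omega'}\le\mu^Ce^{-C_1\sigma}\|U\|+e^{C\tau}\|U\|_\omega.\tag{2.6}$$

**Step 2: the boundary layer.** Consider $\{\psi<(K+2)\varepsilon\}$ in the variable $x/\varepsilon$. There the matrix $A$ and the function $g=\psi/\varepsilon$ satisfy the hypotheses of (2.2) uniformly. For $w$ compactly supported in this layer,
$$
\varepsilon^{-1/2}\mu\|W_2w\|=\sigma^{3/2}\varepsilon^{-2}\|W_2w\|\le C\|W_2Dw\|,\qquad W_2=\exp\big(\sigma(e^{\kappa'\psi/\varepsilon}-1)\big).
$$
Take $w=\theta U$ with $\theta=\vartheta(\mu^{2/3}\psi)\,\vartheta(K+2-\psi/\varepsilon)$. For small $\varepsilon$ the term $\theta DU$ is absorbed.

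The commutator is supported in $\{\psi\le\mu^{-2/3}\}$, where $W_2\le C$, and in $\{(K+1)\varepsilon\le\psi\le(K+2)\varepsilon\}$, where $W_2\le e^{C\sigma}$. On $\{c_0\mu^{-1/2}\le\psi\le K\varepsilon\}$ we have $\theta=1$ and $W_2\ge e^{c\mu^{1/6}}$. By (2.1),
$$
\|U\|\le2\|U\|_{\Omega'}+\mu^Ce^{-c\mu^{1/6}}\big(\|U\|+e^{C\sigma}\|U\|_{\Omega'}\big).
$$
For small $\varepsilon$ this gives $\|U\|\le e^{C_2\sigma}\|U\|_{\Omega'}$, with $C_2$ independent of $C_1$.

Choose $C_1\ge C_2+1$ and insert (2.6). The term $\mu^Ce^{-\sigma}\|U\|$ is absorbed, and (2.4) follows. ∎

## 3. Proof of Theorem A

### 3.1. Observing low modes in time

We claim that, for $u\in E_\lambda$ and $\lambda\ge1$,
$$\|u\|\le e^{C_3\lambda^\gamma}\int_0^{C_3\lambda^{\gamma-1}}\|e^{-tL}u\|_\omega\,dt.\tag{3.1}$$

Normalize $\|u\|=1$. Let $N$ be a large constant times $\lambda^\gamma$, and put $r=N/\lambda$. By Proposition 2.1, $[u]_\lambda\ge e^{-N}$. Since $\|(L/2\lambda)^ku\|\le C2^{-k}$, some $k\le2N$ satisfies $\|(L/2\lambda)^ku\|_\omega\ge e^{-N}$.

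The function $h(t)=(e^{-tL}u)|_\omega$ is entire, and $\|h(t)\|_\omega\le Ce^{2N}$ for $|t|\le2r$. Cauchy's inequality and $k!\le(2N)^k$ give
$$\sup_{|t|\le r}\|h(t)\|_\omega\ge e^{-N}.$$
Apply the two-constants theorem to the subharmonic function $\log\|h\|_\omega$ in $\{|t|<2r\}\setminus[0,r]$. On $\{|t|\le r\}$ the harmonic measure of the slit is bounded below by an absolute constant. Hence $\max_{[0,r]}\|h\|_\omega\ge e^{-CN}$.

Finally, $\|h'(t)\|_\omega\le C\lambda$ for $t\ge0$. So $\int_0^{2r}\|h\|_\omega\,dt\ge e^{-C'N}$, which proves (3.1).

### 3.2. Uniform null controllability

We use the telescoping form of the Lebeau–Robbiano argument, due to L. Miller [12]. Let $y(t)=e^{-tL}u$ with $u\in L^2(\Omega)$, and put $\delta=C_5\lambda^{\gamma-1}$ with $C_5\ge2C_3$.

After time $t+\delta/2$, the spectral component of $y$ above $\lambda$ has norm at most $Ce^{-C_5\lambda^\gamma/2}\|y(t)\|$. Apply (3.1) to the other component on $[t+\delta/2,t+\delta]$. Choosing first $C_4$ and then $C_5$ large, we obtain
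$$
\|y(t+\delta)\|\le e^{C_4\lambda^\gamma}\int_t^{t+\delta}\|y\|_\omega+e^{-2C_4\lambda^\gamma}\|y(t)\|.
$$
For $\lambda_0\ge1$, put
$$\lambda_j=2^j\lambda_0,\qquad t_j=\sum_{i\ge j}C_5\lambda_i^{\gamma-1},\qquad b_j=e^{-2C_4\lambda_j^\gamma}\|y(t_j)\|.$$
Then $b_j\le\int_{t_{j+1}}^{t_j}\|y\|_\omega+b_{j+1}$ and $b_j\to0$. Choose $\lambda_0=\max\{1,(C/T)^{12}\}$ so that $t_0\le T$. Summing over $j$ gives
$$\|e^{-TL}u\|\le e^{C(1+T^{-11})}\int_0^T\|e^{-tL}u\|_\omega\,dt.$$
The usual Hahn–Banach duality gives part 1 for $\varepsilon>0$.

### 3.3. Convergence of the optimal control problems

We need the following standard fact.

> **(H)** If $\varepsilon\to0$, $\xi_\varepsilon\to\xi$ in $L^2$ and $v_\varepsilon\rightharpoonup v$ in $L^2$, then the solutions of (1.1) converge in $C([0,T];L^2)$ to the homogenized solution.

Weak convergence is classical [4]. For fixed $\xi\in H_0^1$, the solutions are bounded in $L^\infty(0,T;H_0^1)\cap H^1(0,T;L^2)$, hence relatively compact in $C([0,T];L^2)$. General data follow by density and the uniform energy estimate.

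By (H), part 1 also holds for $\varepsilon=0$. The same compactness gives existence of optimal controls by the direct method.

*Upper bound for the value.* Let $(y,v)$ be optimal for $m_0(\xi)$, and let $0<\delta<T/2$. The control $v(\cdot+\delta)$ steers $y(\delta)$ to zero at time $T-\delta$. Add the control from part 1 that steers $\xi-y(\delta)$ to zero at time $T/2$, extending both by zero. The sum $v^\delta$ steers $\xi$ to zero at time $T-\delta$, and $v^\delta\to v$ in $L^2$ as $\delta\to0$.

Use $v^\delta$ in the $\varepsilon$-equation with datum $\xi_\varepsilon$. By (H), the state at time $T-\delta$ tends to zero. By part 1, it can be steered exactly to zero during $(T-\delta,T)$ by a control that tends to zero. Letting $\varepsilon\to0$ and then $\delta\to0$ gives $\limsup m_\varepsilon(\xi_\varepsilon)\le m_0(\xi)$.

*Lower bound and controls.* The optimal controls $v_\varepsilon$ are therefore bounded. Along a subsequence, $v_\varepsilon\rightharpoonup\bar v$. By (H), the limit state $\bar y$ vanishes at time $T$ and $\Theta(y_\varepsilon)\to\Theta(\bar y)$. Hence
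$$m_0(\xi)\le\Theta(\bar y)+\|\bar v\|_{L^2}^2\le\liminf m_\varepsilon(\xi_\varepsilon).$$
So the values converge and $\bar v$ is optimal. The norms of the controls converge as well, which gives strong convergence.

*Minimal times.* Exponential decay of free solutions and part 1 give $T_0(\xi)<\infty$. Suppose a control bounded by $R$ reaches zero at time $t$ for $\varepsilon=0$. In the $\varepsilon$-equation it leaves a state that tends to zero. For small $\varepsilon$, part 1 removes this state in any fixed extra time, with a control bounded by $R$. Thus $\limsup T_\varepsilon(\xi_\varepsilon)\le T_0(\xi)$.

Conversely, if $T_\varepsilon(\xi_\varepsilon)<t$ along a subsequence, weak compactness and (H) give $T_0(\xi)\le t$. ∎

## 4. Proof of Theorem C

We first take $d=3$, with coordinates $(x_1,x_2,z)$. Notation in this section is independent of Sections 2 and 3.

The solution will be a chain of approximate Fourier modes whose frequency doubles every half-period. We first solve an equation with a periodic potential. Each link of the chain imposes finitely many linear conditions on that potential, and the key point is that the whole system of conditions is almost diagonal (Lemma 4.3). The potential is removed at the end.

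Let $M$ be large, with $10M\in\pi\mathbb N$. Until $M$ is fixed in §4.5, constants are independent of $M$ and of the indices $n,p$ below.

### 4.1. The unperturbed operator

Fix a smooth function $a_*$ satisfying $a_*(\zeta+10)=10-a_*(\zeta)$, equal to $1$ on $[-7,2]$, strictly increasing on $[2,3]$, and equal to $9$ on $[3,12]$. Set
$$
a(z)=a_*(z/M),\qquad b=10-a,\qquad H_0=-\partial_z^2-a(z)\partial_{x_1}^2-b(z)\partial_{x_2}^2-w(z).
$$
Here $w$ is the $20M$-periodic extension of $\sigma w_*$. The fixed function $w_*\in C_c^\infty(0,6)$ satisfies $0\le w_*\le14$ and $w_*=14$ on $[1,5]$. The number $\sigma\in[0,1]$ is chosen in Lemma 4.1.

Let $\mathcal P$ be the set of pairs $p=(p_1,p_2)$ of positive integers with odd sum. We use the $\ell^1$ norm on pairs and put
$$
e_p=\sin(p_1x_1)\sin(p_2x_2),\qquad\kappa_p=(ap_1^2+bp_2^2)^{1/2},\qquad K_p(z)=\int_0^z\kappa_p.
$$
On $[0,6]$ we have $\kappa_{(2,1)}^2=13$, and $\kappa_p^2\ge25$ for all other $p\in\mathcal P$. Let $J=[-4M,9M]$.

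**Lemma 4.1.** *One can choose $\sigma$ so that, for each $p\in\mathcal P$, the equation $g''=(\kappa_p^2-w)g$ has solutions $\phi_p^\pm$ on $J$ with*
$$
|\phi_p^\pm|+|p|^{-1}|(\phi_p^\pm)'|\le Ce^{\pm K_p},\qquad |W_p|\ge c|p|,
$$
*where $W_p=(\phi_p^+)'\phi_p^--\phi_p^+(\phi_p^-)'$. In addition:*

- *If $p\ne(2,1)$, then $\phi_p^\pm\ge ce^{\pm K_p}$.*
- *If $p=(2,1)$, then $\phi_p^-(0)=0$, and $\phi_p^-\ge ce^{-K_p}$ on $[6,9M]$.*

*For the equation with $w$ replaced by $0$, the conclusions stated for $p\neq(2,1)$ hold for all $p$.*

*Proof.* Prescribe $\phi_p^+=e^{K_p}$ on $[-4M,0]$ and $\phi_p^-=e^{-K_p}$ on $[3M,9M]$.

Suppose first that $p\ne(2,1)$ or $w=0$. Then $\nu=(\kappa_p^2-w)^{1/2}$ satisfies
$$\nu\asymp|p|,\qquad \int_J|\nu'|\le C|p|,\qquad \int_J|\nu-\kappa_p|\le C.$$
The function $s=(\phi_p^+)'/\phi_p^+$ solves $s'=\nu^2-s^2$ and initially equals $\nu$. It therefore stays between $\min\nu$ and $\max\nu$. The identity
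$$(s-\nu)'=-(s+\nu)(s-\nu)-\nu'$$
then gives $\int_J|s-\nu|\le C$. Thus $\phi_p^+\asymp e^{K_p}$ and $s\asymp|p|$. The same argument, run backwards, applies to $\phi_p^-$. The Wronskian bound follows.

Now let $p=(2,1)$. The preceding argument applies to $\phi_p^-$ on $[6,9M]$. For $\sigma=0$ this solution is positive. For $\sigma=1$ it solves $g''=-g$ on $[1,5]$, so it has a zero there. Take the least $\sigma$ for which it has a zero in $[0,6]$. By continuity it is nonnegative on $[0,6]$. An interior zero would be double, so the zero is at $z=0$.

The equation has bounded coefficients on $[0,6]$, so $|W_p|=|(\phi_p^-)'(0)|\asymp1$. For $z\le0$, $\phi_p^-$ is a bounded multiple of $\sinh(\sqrt{13}\,z)$. For $z\ge6$, $\phi_p^+$ is a combination, with bounded coefficients, of the two solutions for $w=0$. This gives the remaining upper bounds. ∎

### 4.2. The chain of modes

For $n\ge0$, put $k_n=2^{n+1}$ and $z_n=10Mn$. Let
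$$
p^n=\begin{cases}(k_n,1)&n\text{ even},\\(1,k_n)&n\text{ odd},\end{cases}\qquad J_0=[0,9M],\qquad J_n=z_n+J\quad(n\ge1).
$$
Let $h_n$ be positive multiples of $e^{-K_{p^n}}$, normalized by $h_0(0)=1$ and by $h_n=h_{n+1}$ at $z_n+7.5M$. On the overlap $J_n\cap J_{n+1}=z_n+[6M,9M]$,
$$\kappa_{p^n}-\kappa_{p^{n+1}}=\sqrt{9k_n^2+1}-\sqrt{9+4k_n^2}\ge k_n/2.$$
Consequently
$$
\frac{h_{n+1}}{h_n}\le e^{-k_nM/4}\ \text{ on }z_n+[6M,7M],\qquad
\frac{h_n}{h_{n+1}}\le e^{-k_nM/4}\ \text{ on }z_n+[8M,9M].\tag{4.1}
$$

For $F=\sum_{p\in\mathcal P}F_p(z)e_p$ with continuous real coefficients on $J_n$, define
$$\|F\|_n=\sum_{p\in\mathcal P}e^{|p-p^n|}\sup_{J_n}\frac{|F_p|}{h_n}.$$
If $q_1+q_2$ is even, the product formulas for sine and cosine give
$$\|\cos(q_1x_1)\cos(q_2x_2)F\|_n\le e^{|q|}\|F\|_n.\tag{4.2}$$

**Local coordinates.** When working on one $J_n$, we translate $z_n$ to $0$ and, for odd $n$, exchange $x_1$ and $x_2$. Then $J_n\subset J$ and $p^n=(k_n,1)$. The operator $H_0$ keeps its form, except that $w=0$ for odd $n$. So Lemma 4.1 applies on every $J_n$.

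For $n=0$ and $p\ne p^0$, we replace $\phi_p^+$ by
$$\phi_p^+-\frac{\phi_p^+(0)}{\phi_p^-(0)}\,\phi_p^-,$$
keeping the notation. This solution vanishes at $0$. The Wronskian and the upper bounds on $J_0$ are preserved. The lower bound persists on $[1,9M]$, because the original quotient $\phi_p^-/\phi_p^+$ decays at a rate at least $c$.

Let $f_n$ be the multiple of $\phi_{p^n}^-$ that equals $h_n$ at the right end of $J_n$, and put $u_n^0=f_ne_{p^n}$. Then
$$H_0u_n^0=0,\qquad\|u_n^0\|_n\le C,\qquad\|\partial_zu_n^0\|_n\le Ck_n,\qquad u_0^0|_{z=0}=0.$$

### 4.3. The linear problem on one interval

Work in local coordinates. The ratio $t(z)=a(z)/b(z)$ increases from $1/9$ to $9$ on $J$, strictly on $[2M,3M]$, and it is $C/M$-Lipschitz. We have
$$\kappa_p^2-\kappa_{p^n}^2=b\,\big(p_2^2-1-(k_n^2-p_1^2)\,t\big).\tag{4.3}$$
Call $(n,p)$ *resonant* if
$$p_1<k_n\quad\text{and}\quad t_{n,p}:=\frac{p_2^2-1}{k_n^2-p_1^2}\in(1/9,9).$$
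In that case $p_2>1$. Let $\zeta_{n,p}\in(2M,3M)$ be the point where $t=t_{n,p}$.

For nonresonant $(n,p)$, the expression (4.3) does not change sign. Let $\zeta_{n,p}$ be the right endpoint of $J_n$ if (4.3) is everywhere nonnegative, and the left endpoint otherwise. The left endpoint never occurs for $n=0$, since $p_1<2$ forces $p_2\ge2$ and $t_{0,p}\ge1$.

In every case, the function
$$\Gamma_{n,p}=e^{K_p}h_n$$
is nondecreasing to the left of $\zeta_{n,p}$ and nonincreasing to the right.

Call $F$ *admissible on $J_n$* if $\|F\|_n<\infty$ and $\int_{J_n}\phi_p^+F_p=0$ for every resonant $(n,p)$. For $n=0$ we also require $\int_{J_0}f_0F_{p^0}=0$.

**Lemma 4.2.** *There are linear operators $S_n$ on admissible functions such that $H_0S_nF=F$, $(S_0F)|_{z=0}=0$, and*
$$k_n\|S_nF\|_n+\|\partial_zS_nF\|_n\le CM\|F\|_n.$$

*Proof.* Write $J_n=[z_-,z_+]$. Define
$$
I_p(z)=\int_{z_-}^z\phi_p^+F_p\quad(z<\zeta_{n,p}),\qquad I_p(z)=-\int_z^{z_+}\phi_p^+F_p\quad(z>\zeta_{n,p}).
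$$
By admissibility, $I_p$ extends to a primitive of $\phi_p^+F_p$ on $J_n$. Put $S_nF=\sum g_pe_p$, where
$$g_p(z)=W_p^{-1}\Big(\phi_p^+(z)\int_z^{z_+}\phi_p^-F_p+\phi_p^-(z)I_p(z)\Big).$$
Differentiation gives $-g_p''+(\kappa_p^2-w)g_p=F_p$.

Suppose $|F_p|\le h_n$. Since $\kappa_{p^n}\ge k_n$, the first integral is at most $Ce^{-K_p(z)}h_n(z)/k_n$ in absolute value. The monotonicity of $\Gamma_{n,p}$ gives $|I_p|\le CM\Gamma_{n,p}$. Hence
$$|p|\,|g_p|+|g_p'|\le CMh_n.$$
This suffices when $|p|\ge k_n/6$. If $|p|<k_n/6$, then $\kappa_p\le k_n/2$, so $\Gamma_{n,p}$ decays at a rate at least $k_n/2$. Then $|I_p|\le C\Gamma_{n,p}/k_n$ and $|g_p|\le Ch_n/k_n$. Summing over $p$ proves the estimate.

Let $n=0$. For $p\ne p^0$ we have $\phi_p^+(0)=I_p(0)=0$. For $p=p^0$, the equality $g_p(0)=0$ follows from $\phi_p^-(0)=0$ and the extra admissibility condition. ∎

### 4.4. One periodic potential can satisfy all the conditions

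Fix $\delta\in(0,1)$ such that $t$ changes by a factor at most $2$ on intervals of length $\delta M$. Fix $\beta\in C_c^\infty(-\delta,\delta)$ with $0\le\beta\le1$ and $\beta=1$ on $[-\delta/2,\delta/2]$. For resonant $(n,p)$, define in local coordinates
$$
\beta_{n,p}(z)=\beta\Big(\frac{z-\zeta_{n,p}}M\Big),\qquad
V_{n,p}=2\beta_{n,p}(z)\cos\big((k_n-p_1)x_1\big)\frac{\sin(p_2x_2)}{\sin x_2}.
$$
Add one extra index $(0,p^0)$, with $V_{0,p^0}=\beta_{0,p^0}(z)=\beta(z-7)$. Let $\mathcal I$ be the resulting index set.

Extend each $V_{n,p}$ with period $20M$ in $z$. It is smooth, and even in $x_1$ and in $x_2$. Its support lies in $z_n+(0,4M)+20M\mathbb Z$. Hence it vanishes on $J_{n'}$ when $n'-n$ is odd.

Let $\mathcal C$ be the space of real sequences $\alpha$ on $\mathcal I$ with finite norm
$$\|\alpha\|=\sum_{\mathcal I}e^{|p-p^n|}|\alpha_{n,p}|,$$
and put $V_\alpha=\sum\alpha_{n,p}V_{n,p}$. This series converges in every $C^r$, because $\|V_{n,p}\|_{C^r}\le C_r(1+|p-p^n|)^{r+1}$.

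The quotient $\sin(p_2x_2)/\sin x_2$ is the sum of $\cos(jx_2)$ over $j=1-p_2,3-p_2,\dots,p_2-1$. For these $j$, the integer $k_n-p_1+j$ is even. So (4.2) gives
$$\|V_\alpha F\|_n\le C\|\alpha\|\,\|F\|_n\qquad\text{for all }n.\tag{4.4}$$

Normalize the admissibility conditions by setting
$$\ell_{n,p}(F)=\int_{J_n}\phi_p^+F_p\ \Big/\int_{J_n}\phi_p^+f_n\beta_{n,p},$$
with $f_0$ in place of $\phi_p^+$ for the extra index. Then
$$|\ell_{n,p}(F)|\le C\sup_{J_n}|F_p|/h_n.\tag{4.5}$$
For resonant indices this holds because, by monotonicity, the interval $|z-\zeta_{n,p}|\le\delta M/2$ carries a fixed proportion of $\int_{J_n}\Gamma_{n,p}$. For the extra index it follows directly from Lemma 4.1.

**Lemma 4.3.** *For large $M$, the operator $\mathcal M\alpha=\big(\ell_{n,p}(V_\alpha u_n^0)\big)_{(n,p)\in\mathcal I}$ satisfies $\|\mathcal M-I\|_{\mathcal C\to\mathcal C}\le1/2$.*

*Proof.* Since $\mathcal C$ is a weighted $\ell^1$ space, it suffices to estimate each column. The function $V_{0,p^0}u_{n'}^0$ contains only the nonresonant mode $p^{n'}$. So the extra column is the corresponding unit vector.

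Let $(n,p)$ be resonant and put $q=k_n-p_1$. Only rows with $n'-n$ even matter. For these, in local coordinates,
$$
V_{n,p}u_{n'}^0=\beta_{n,p}f_{n'}\big[\sin((k_{n'}-q)x_1)+\sin((k_{n'}+q)x_1)\big]\sin(p_2x_2).
$$
The second mode is never resonant. Neither mode affects the extra row, since $p_2>1$. For $n'=n$ we obtain just the diagonal entry, which equals $1$.

For $n'\ne n$, an entry occurs only if $p'=(|k_{n'}-q|,p_2)$ belongs to $\mathcal P$ and $(n',p')$ is resonant. In that case $q<2k_{n'}$ and
$$t_{n',p'}=\frac{p_2^2-1}{q\,(2k_{n'}-q)}.$$
This formula also holds for $n'=n$. Distinct values of $k_{n'}$ with the same parity of $n'$ differ by a factor at least $4$. Hence so do the numbers $t_{n',p'}$. They all lie in $(1/9,9)$, so the column has at most three off-diagonal entries.

Fix one of them. Write $\Gamma=\Gamma_{n',p'}$ and $q'=k_{n'}-p_1'\in[1,q]$. On $\operatorname{supp}\beta_{n,p}$ we have $t/t_{n,p}\in[1/2,2]$, and hence $|t-t_{n',p'}|\ge1/18$.

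Resonance implies $p_2\le3k_{n'}+1$. By (4.3),
$$(\log\Gamma)'=\kappa_{p'}-\kappa_{p^{n'}}=r(z)\,(t_{n',p'}-t(z)),\qquad r(z)\asymp q'.$$
Since $t$ is monotone and $C/M$-Lipschitz, it follows that
$$\Gamma\le e^{-cMq'}\max\Gamma\quad\text{on }\operatorname{supp}\beta_{n,p}.$$
Also $\Gamma\ge c\max\Gamma$ within distance $1/q'$ of $\zeta_{n',p'}$. Therefore
$$|\ell_{n',p'}(V_{n,p}u_{n'}^0)|\le CMq'e^{-cMq'}\le CMe^{-cM}.$$

Finally, $|p'-p^{n'}|=q'+p_2-1\le|p-p^n|$, so the weight of the row is at most that of the column. Thus $\|\mathcal M-I\|\le CMe^{-cM}$. ∎

### 4.5. Gluing

For $n\ge1$, choose smooth cutoffs $\theta_n(z)$ supported in the interior of $J_n$ and equal to $1$ on $z_n+[-3M,8M]$. Let $\theta_0$ equal $1$ on $[0,8M]$ and vanish near and beyond $9M$. Choose them uniformly bounded in $C^2$.

Let $\mathcal X$ be the Banach space of sequences $N=(N_n)_{n\ge0}$ with $\|N\|=\sum_n\|N_n\|_n<\infty$. Given $N\in\mathcal X$, set
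$$
\alpha=\mathcal M^{-1}\big(\ell_{n,p}(N_n)\big)_{\mathcal I},\qquad V=V_\alpha,\qquad g_n=S_n(N_n-Vu_n^0),\qquad u_n=u_n^0+g_n.
$$
The definition of $\alpha$ makes every $N_n-Vu_n^0$ admissible. The objects $\alpha$, $V$ and $g_n$ are linear in $N$. By (4.4), (4.5) and Lemmas 4.2 and 4.3,
$$\|\alpha\|\le C\|N\|,\qquad k_n\|g_n\|_n+\|\partial_zg_n\|_n\le CM\|N\|.\tag{4.6}$$
Moreover,
$$(H_0+V)u_n=N_n+Vg_n\quad\text{on }J_n.\tag{4.7}$$

Define on $J_n$
$$R_n=\sum_{j=n\pm1,\ j\ge0}\big(\theta_j''u_j+2\theta_j'\,\partial_zu_j\big).$$
This function is supported in $z_n+([-2M,-M]\cup[6M,7M])$, where $\theta_n=1$. We seek a fixed point of
$$\mathcal T(N)=(R_n-Vg_n)_{n\ge0}.$$

By (4.1), (4.6) and the bound $|p^{n+1}-p^n|\le3k_n$,
$$
\sum_n\|R_n\|_n\le C\sum_ne^{3k_n-k_nM/4}\,(k_n+M\|N\|)\le Ce^{-M/4}(1+M\|N\|).
$$
The map $N\mapsto(R_n)$ is affine, and the same computation bounds its linear part by $CMe^{-M/4}$. By (4.4) and (4.6), the quadratic map $N\mapsto(Vg_n)$ comes from a bilinear map of norm at most $CM\sum_nk_n^{-1}\le CM$.

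Hence, for large $M$, $\mathcal T$ is a contraction of the ball $\|N\|\le e^{-M/8}$ into itself. Take its fixed point and put
$$u=\sum_{n\ge0}\theta_nu_n.$$
By (4.7), $(H_0+V)u_n=R_n$ on $J_n$. Each of the two transition intervals of a cutoff lies in exactly one neighbouring $J_n$. Therefore
$$(H_0+V)u=\sum_n\theta_nR_n-\sum_j\big(\theta_j''u_j+2\theta_j'\,\partial_zu_j\big)=0\qquad(z>0).$$

The function $u$ is $C^1$, odd in $x_1$ and in $x_2$, and zero at $z=0$. It is not identically zero for large $M$, since its $e_{p^0}$ coefficient at $z=7$ is at least $c-CMe^{-M/8}$. Fix such an $M$.

Let $h=h_n$ on $z_n+[-2.5M,7.5M]$. This function is continuous on $[0,\infty)$ and dominates $h_n$ on $J_n$. It satisfies $-h'/h\ge k_n\ge2^{z/(10M)}$ on the $n$th interval. Thus
$$|u|\le Ch\le C\exp(-e^{cz}).$$
By interior and boundary elliptic estimates, $u$ is smooth up to $z=0$, and all its derivatives satisfy bounds of the same form with a common $c>0$.

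### 4.6. Removing the potential

Let $\varphi>0$ be the ground state of $H_0+V$ on $\mathbb T^2\times(\mathbb R/20M\mathbb Z)$. Denote its eigenvalue by $-\Lambda$, and normalize $\varphi^2$ to have mean $1$. By uniqueness, $\varphi$ is even in $x_1$ and in $x_2$. With $B=\operatorname{diag}(a,b,1)$,
$$-\operatorname{div}\big(\varphi^2B\nabla(u/\varphi)\big)=\Lambda\varphi^2\,(u/\varphi).$$

We remove the density by Knothe's triangular change of variables. Let $r_2(x_2,z)$ be the mean of $\varphi^2$ in $x_1$, and let $r_1(z)$ be its mean in $(x_1,x_2)$. Define
$$
\Psi(x_1,x_2,z)=\Big(\int_0^{x_1}\frac{\varphi^2(s,x_2,z)}{r_2(x_2,z)}\,ds,\ \int_0^{x_2}\frac{r_2(s,z)}{r_1(z)}\,ds,\ \int_0^zr_1(s)\,ds\Big).
$$
This is a smooth diffeomorphism with $\det\Psi'=\varphi^2$. It commutes with the period translations and with both reflections, and it preserves $\{z>0\}$. Put
$$A=(\Psi'B\,\Psi'^{\,T})\circ\Psi^{-1},\qquad\Upsilon=(u/\varphi)\circ\Psi^{-1}.$$
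Then $-\operatorname{div}(A\nabla\Upsilon)=\Lambda\Upsilon$, and $\Upsilon$ has the required symmetry, boundary value and decay. Multiplying by $\Upsilon$ and integrating shows that $\Lambda>0$.

Rescaling all variables by the integer $10M/\pi$ makes $A$ periodic with period $2\pi$ in each variable. For $d>3$, add an identity block to $A$ and multiply $\Upsilon$ by the sines of the new variables, keeping $z$ as the last coordinate. ∎

## 5. Proof of Theorem B

Take $A,\Lambda,\Upsilon$ from Theorem C. The reflection symmetries make $A_0$ diagonal. Odd reflection therefore reduces the homogenized equation on either domain to a constant coefficient heat equation on $\mathbb T^d$. That equation is null controllable from every nonempty open set, in every time, with bounded controls [10]. Since free Dirichlet solutions decay exponentially, both $m_0(\xi)$ and $T_0(\xi)$ are finite for every $\xi$.

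Let $\eta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $j\ge1$, the function $\eta(x_d)\Upsilon(jx)$ vanishes on $\partial\Omega$ and has $L^2(\Omega)$ norm at least $cj^{-1/2}$. Let $\Upsilon_j$ be its normalization to unit norm, and put
$$r_j=-\operatorname{div}(A_{1/j}\nabla\Upsilon_j)-\Lambda j^2\Upsilon_j.$$
The function $r_j$ is supported in $\{x_d\ge1\}$, and $\omega$ lies at positive distance from $\{x_d=0\}$. By Theorem C, for large $j$,
$$\|r_j\|_{L^2(\Omega)}+\|\Upsilon_j\|_{L^2(\omega)}\le\exp(-e^{cj}).\tag{5.1}$$

Define $\xi=\sum_{j\ge1}s_j3^{-j}\Upsilon_j$, choosing the signs $s_j=\pm1$ successively so that
$$s_j\Big(\sum_{i<j}s_i3^{-i}\Upsilon_i,\ \Upsilon_j\Big)\ge0.$$
The series converges in every $C^r(\overline\Omega)$, and $\xi$ does not depend on $\omega$. Moreover,
$$|(\xi,\Upsilon_j)|\ge3^{-j}-\sum_{i>j}3^{-i}=\tfrac12\,3^{-j}.$$

Let $\varepsilon=1/j$, and suppose that $v$ steers $\xi$ to zero at some time $S$. Then
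$$\frac d{dt}(y,\Upsilon_j)=-\Lambda j^2(y,\Upsilon_j)-(y,r_j)+(1_\omega v,\Upsilon_j),$$
and $\|y(t)\|_{L^2}\le\|\xi\|_{L^2}+\|v\|_{L^1(0,S;L^2(\omega))}$. Multiply by $e^{\Lambda j^2t}$, integrate over $(0,S)$, and use (5.1). We obtain
$$
\tfrac12\,3^{-j}\le\exp\big(\Lambda j^2S-e^{cj}\big)\,(1+S)\,\big(\|\xi\|_{L^2}+\|v\|_{L^1(0,S;L^2(\omega))}\big).
$$

If $S=T$ is fixed, this forces $\|v\|_{L^2((0,T)\times\omega)}\ge\exp(e^{cj/2})$ for large $j$. Since $\Theta\ge0$, the lower bound for $m_\varepsilon(\xi)$ follows.

If instead $\|v(t)\|_{L^2(\omega)}\le R$, the right-hand side is at most $C\exp\big((\Lambda j^2+2)S-e^{cj}\big)$. Hence $S\ge e^{cj/2}$ for large $j$, which is the lower bound for $T_\varepsilon(\xi)$. ∎
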